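\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gm}{\mathfrak{g}^{\mathfrak{m}}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\MT}{\mathcal{MT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SPD}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}_c}
\newcommand{\EE}{\mathcal{E}}
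\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\Pexp}{\mathscr{P}\!\exp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\title[The motivic Lie algebra of a number ring]{The motivic Lie algebra of a number ring in the cohomology of its general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\OO$ be the ring of integers of any number field. We prove that the motivic Lie algebra of mixed Tate motives over $\OO$ is canonically isomorphic, over $\QQ$, to the Lie algebra of primitive Hecke-trivial classes of degree $2n$ in the compactly-supported cohomology of the locally symmetric spaces of $\GL_n$ over $\OO$. For $\OO=\ZZ$ and with real coefficients, an embedding was found by Brown, Panzer and Portner using graph complexes. We show instead that the dual homology underlies an unramified mixed Tate motive, and compute its single-valued periods with Thom forms. Every mixed Tate motive over $\OO$ embeds into a sum of Tate twists of this motive.
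\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field with $r_1$ real and $r_2$ complex places, and let $\OO$ be its ring of integers. The category $\MT(\OO)$ of mixed Tate motives over $\OO$ consists of the finite-dimensional graded representations of a graded Lie algebra $\gm$ over $\QQ$. This motivic Lie algebra is free, with $d_n=\dim K_{2n-1}(\OO)\otimes\QQ$ generators in degree $n$ \cite{DG}. By the theorems of Dirichlet and Borel \cite{Bor},
\begin{equation}\label{eq:dn}
d_1=r_1+r_2-1,\qquad d_n=r_2\ \ (n\text{ even}),\qquad d_n=r_1+r_2\ \ (n\geq3\text{ odd}).
\end{equation}
For $\OO=\ZZ$, Brown, Panzer and Portner \cite{BPP} embedded $\gm\otimes\RR$ into the compactly-supported cohomology of the locally symmetric spaces of $\GL_n(\ZZ)$. They reach $\gm$ through the graph complex and the fundamental group of $\PP^1\setminus\{0,1,\infty\}$, on which it acts faithfully \cite{Br12}. That route is particular to $\ZZ$. Here we extend their theorem to every number field, replace $\RR$ by $\QQ$, and determine the image.

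A \emph{lattice} is a finitely generated projective $\OO$-module $V$. Let $\SPD(V)$ be the space of \emph{metrics} on $V$, that is, of positive definite hermitian forms on the $K\otimes\RR$-module $V\otimes\RR$. Put
\[
Y_n=\coprod_{\operatorname{rank}V=n}\SPD(V)/\GL(V),\qquad \HH=\bigoplus_{n\geq0}H^\bullet_c(Y_n;\QQ).
\]
The space $Y_n$ has one component for each ideal class if $n\geq1$. By \cite[\S1.7]{BCGP}, $\HH$ is a graded-cocommutative Hopf algebra; see also \cite{AMP,PP}. For a prime $\pp$ of $\OO$ and $n\geq1$, let $T_\pp$ be the Hecke operator which \emph{averages} over the sublattices $V'\subset V$ with $V/V'\cong\OO/\pp$. In rank $0$ let $T_\pp=1$. A class is \emph{Hecke-trivial} if every $T_\pp$ fixes it.

\begin{thm}\label{thm:1}
For every number field there is a canonical embedding of graded Lie algebras over $\QQ$,
\[
\iota\colon\gm\lhook\joinrel\longrightarrow\bigoplus_{n>0}H_c^{2n}(Y_n;\QQ),
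\]
whose image is exactly the subspace of primitive Hecke-trivial classes. It remains injective after restriction to the components $\SPD(\OO^n)/\GL_n(\OO)$.
\end{thm}

The map $\iota$ exists because the Borel--Moore homology of the $Y_n$ is itself motivic.

\begin{thm}\label{thm:2}
For each $q\in\ZZ$ there is a canonical ind-object $\NN_q$ of $\MT(\OO)$, of non-negative weights, with
\[
\gr^W_{2n}\NN_q=H^{\mathrm{BM}}_{2n+q}(Y_n;\QQ)\otimes\QQ(-n)\qquad(n\geq 0).
\]
The resulting action of $\xi\in\gm$ on $\HH$ is right multiplication by $\iota(\xi)$. Each $\NN_q$ is injective, and every mixed Tate motive over $\OO$ embeds into a finite sum of Tate twists of $\NN_0$.
\end{thm}

Thus $\NN_0$ generates $\MT(\OO)$, as the fundamental group of $\PP^1\setminus\{0,1,\infty\}$ generates $\MT(\ZZ)$. It is built from projective spaces over $\OO$ and linear maps between them.

We can also describe $\iota$ on generators. For $\sigma\colon K\to\CC$, the Borel form
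\[
\omega_\sigma^{2n-1}=\tr\big((h_\sigma^{-1}dh_\sigma)^{2n-1}\big),\qquad h\in\SPD(V),
\]
determines a class $[\omega^{2n-1}_{\sigma,c}]\in H_c^{2n}(Y_n;\CC)$; see \S\ref{sec:canonical}. On the motivic side, comparing the Hodge filtration at $\sigma$ with its complex conjugate gives the single-valued element $\psi_\sigma$ of the unipotent motivic Galois group; see \S\ref{sec:background}. There are unique $\phi_{n,\sigma}\in\gm_n\otimes\CC$ for which it is the path-ordered exponential
\begin{equation}\label{eq:phi}
\psi_\sigma=\Pexp\int_0^1\sum_{n\geq1}(t^2-t)^{n-1}\phi_{n,\sigma}\,dt .
\end{equation}

\begin{thm}\label{thm:3}
The elements $\phi_{n,\sigma}$ generate $\gm\otimes\CC$, and $\iota(\phi_{n,\sigma})=[\omega^{2n-1}_{\sigma,c}]$.
\end{thm}

For $K=\QQ$ this shows that $\iota\otimes\RR$ is the embedding of \cite{BPP}, up to a sign convention. That embedding is therefore defined over $\QQ$, and so is its counterpart for the moduli spaces $\mathcal{A}_n$ of abelian varieties (Corollary~\ref{cor:Z}).

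Besides \cite{BPP}, the closest earlier results are the following. Freeness of the first eleven classes over $\ZZ$ was proved in \cite{BCGP}. Patzt and Willwacher \cite{PW} independently obtained a free Lie algebra with one generator in each odd degree $\geq3$, with complex coefficients, over every principal ideal domain contained in $\CC$; see also \cite{Wil}. For $K\neq\QQ$ this is smaller than $\gm\otimes\CC$. Kupers, Rudenko and Sierra \cite{KRS1,KRS2} identified the motivic Lie coalgebra of the \emph{field} $K$ with a part of the $E_\infty$-homology of the groups $\GL_n(K)$. Finally, Franke \cite{Fra} computed the Hecke-trivial summand of the cohomology of congruence groups, using Eisenstein series and a complex built from compact duals. Theorem~\ref{thm:hecke} below is a version of his computation which keeps track of the product in $\HH$. Our proofs of Theorems~\ref{thm:1}--\ref{thm:3} do not depend on these results.

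\subsection{Overview}
The Borel--Moore homology of $Y_n$ is computed by a complex of flags in lattices $V$ of rank $n$. Attach to each flag the compactly-supported cohomology $\QQ(-n)[-2n]$ of the affine space $V$. The complexes for different $n$ can then be joined by one further face map, which discards $V$ and restricts to the largest proper step of the flag. This restriction is zero on cohomology, but it produces extensions of Tate motives. The result is the motive of Theorem~\ref{thm:2}.

To compute these extensions, we represent the generator of $H^{2n}_c(V\otimes_\sigma\CC)$ by a Thom form. The flat connection gives a representative in $F^n$, and its adjoint with respect to the metric gives one in $\overline F{}^n$. Along the segment joining the two connections, the restriction of the Thom form to a subspace involves the Euler form of the quotient. In rank $n$ this Euler form is
\[
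-(t^2-t)^{n-1}\,dt\wedge\omega_\sigma^{2n-1}.
\]
It follows that $\phi_{n,\sigma}$ acts on $\HH$ as multiplication by $[\omega^{2n-1}_{\sigma,c}]$.

The Thom forms are those of Mathai and Quillen \cite{MQ}, and the segment of connections is classical \cite{BL}. Expansions of the shape \eqref{eq:phi} occur in Goncharov's twistor connections \cite{Gon} and in the work of Rossi and Willwacher \cite{RW}. Their link with the Borel classes over $\ZZ$ is due to \cite{BPP}, building on \cite{Por}.

\subsection{Summary}
In \S\ref{sec:forms} we set up a de Rham model for $\HH$ and compute the cohomology of the subalgebra generated by invariant forms. In \S\ref{sec:hecke} we show that this cohomology is the Hecke-trivial part of $\HH\otimes\CC$. The motive is constructed in \S\ref{sec:motive}, and its periods are computed in \S\ref{sec:periods}. The main theorems follow in \S\ref{sec:proofs} by a count of dimensions.

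\subsection{Further directions and open questions}
\subsubsection{The whole diagonal}
The Hecke condition in Theorem~\ref{thm:1} cannot be omitted in general. Indeed $H^2_c(Y_1)$ consists of primitive classes, and its dimension is $d_1$ times the class number. We do not determine for which fields the condition is automatic. For $K=\QQ$ this is the surjectivity part of \cite[Question~1.17]{BCGP}.

\subsubsection{Polylogarithms}
We expect the dual of $\iota$ to agree with the realisation map of \cite{KRS1} under $\GL_n(\OO)\subset\GL_n(K)$, but have not proved it.

\section{Canonical forms and flags}\label{sec:forms}

\subsection{A de Rham model}
We write $A(Y)$ for the complex-valued smooth forms on an orbifold $Y$. Let $J\subset\{1,\dots,n-1\}$. A flag of type $J$ in a lattice $V$ of rank $n$ is a chain of direct summands $V_j$ of rank $j$, for $j\in J$. We put $V_0=0$ and $V_n=V$. Let $Y_J$ be the orbifold of lattices of rank $n$ with a metric and a flag of type $J$. One can forget a step of the flag, or pass to $V_j$ or $V/V_j$ with the induced metric and flag. Pull-backs along these maps are suppressed from the notation.

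Let $\eps_1,\eps_2,\dots$ be symbols of degree one, which anticommute with each other and with odd forms, and let $\eps_J=\prod_{j\in J}\eps_j$. Define
\[
\EE_0=\CC,\qquad \EE_n=\bigoplus_J\eps_J\,A(Y_J)\,\eps_n,\qquad D=d+\sum_{0<j<n}\eps_j .
\]
To multiply $\beta\in\EE_m$ by $\beta'\in\EE_{n-m}$, evaluate $\beta$ on $V_m$ and $\beta'$ on $V/V_m$, replace each $\eps_j$ in $\beta'$ by $\eps_{m+j}$, and take the wedge product. This makes $\EE=\bigoplus\EE_n$ a differential graded algebra.

The $Y_J$ classify the non-degenerate simplices of the Waldhausen construction of $\OO$. So $\EE$ is the de Rham complex of the graded pieces of its rank filtration, with the Alexander--Whitney product. Its cohomology is the first page of Quillen's spectral sequence, which is the Hopf algebra $\HH\otimes\CC$ of \cite{BCGP}. The coproduct is induced by the orthogonal sum of flagged lattices, and the rational structure is obtained by using singular cochains in place of forms.

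\subsection{Rescaling along a flag}
At a point of $Y_J$ with metric $h$, let $\pi_j$ be the orthogonal projection onto $V_j^\perp$. For $s\in(0,1]^J$ put
\[
a=\prod_{j\in J}s_j^{\pi_j},\qquad h_s(v,w)=h(a^{-1}v,a^{-1}w).
\]
This is the geodesic action of \cite{BS}. It does not change the metric on the smallest non-zero step of the flag.

Consider forms on $Y_J\times(0,1]^J$, possibly depending on further variables, which are polynomials in the $s_j$, $\log s_j$ and $ds_j/s_j$ with smooth coefficients independent of $s$. Congruences modulo $s_j$ refer to this algebra, in which $s_j$ generates a $d$-stable ideal. Call such a form \emph{tame} if, for each $j$, its reduction modulo $s_j$ involves neither $\log s_j$ nor $ds_j/s_j$. This reduction is then its restriction to $s_j=0$.

For tame $\alpha$, define $\langle\alpha\rangle$ by keeping the terms which contain every $ds_j$, replacing each $ds_j$ by $\eps_j$, and integrating over the cube. The integral converges, and Stokes' formula reads
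\begin{equation}\label{eq:stokes}
d\langle\alpha\rangle=\langle d\alpha\rangle+\sum_{j\in J}\eps_j\big(\langle\alpha|_{s_j=0}\rangle-\langle\alpha|_{s_j=1}\rangle\big).
\end{equation}
A \emph{tame family} of rank $n$ is a collection $\alpha=(\alpha_J)_J$ of tame forms with $\alpha_J|_{s_j=1}=\alpha_{J\setminus j}$. Put $I(\alpha)=\sum_J\langle\alpha_J\rangle\eps_n\in\EE_n$. By \eqref{eq:stokes},
\begin{equation}\label{eq:DI}
DI(\alpha)=I(d\alpha)+\sum_J\sum_{j\in J}\eps_j\langle\alpha_J|_{s_j=0}\rangle\eps_n .
\end{equation}

Fix $\sigma\colon K\to\CC$. The spaces $V^\sigma=V\otimes_\sigma\CC$ form a flat bundle with a hermitian metric. In a local unitary frame adapted to the flag, the flat connection is $d+B$ with $B$ block upper triangular, and $a$ is diagonal. Multiplying the frame by $a$ makes it unitary for $h_s$. In the new frame, the flat connection and the endomorphism-valued form $h_s^{-1}dh_s$ have matrices
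\[
B_s=a^{-1}Ba+d\log a,\qquad \theta_s=-(B_s+B_s^*).
\]
The entry $(i,k)$ of $B_s$ is divisible by $s_j$ if $i\leq j<k$. Hence, with one and two primes denoting the objects attached to $V_j$ and $V/V_j$,
\begin{equation}\label{eq:block}
a=a'\oplus\lambda a'',\qquad B_s\equiv B'_s\oplus(B''_s+d\log\lambda)\pmod{s_j},\qquad \lambda=\prod_{i\in J,\ i\leq j}s_i .
\end{equation}

\subsection{Canonical forms}\label{sec:canonical}
If $\theta$ is an $r\times r$ matrix of one-forms, then $\tr\theta^{2k}=0$ for $k\geq1$. The Cayley--Hamilton theorem, applied to $\theta^2$, gives
\begin{equation}\label{eq:CH}
\theta^{2r}=0 .
\end{equation}
Adding a scalar one-form to $\theta$ changes neither $\theta^2$ nor, for $k\geq2$, the trace of $\theta^{2k-1}$.

For $k\geq2$, let $L_k$ be the span of the forms $\omega_\sigma^{2k-1}$. They vanish in rank less than $k$ by \eqref{eq:CH}. In rank at least $k$, the only relations among them are $\omega^{2k-1}_{\bar\sigma}=(-1)^{k-1}\omega_\sigma^{2k-1}$. Let $L_1$ be the span of the forms $\omega^1_\sigma-[K:\QQ]^{-1}\sum_{\sigma'}\omega^1_{\sigma'}$. The subtracted term is exact on $Y_n$, being a multiple of the logarithmic differential of the covolume. Comparing with \eqref{eq:dn}, we have
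\begin{equation}\label{eq:dimL}
\dim L_k=d_k\qquad(k\geq1).
\end{equation}
The $\GL_n(K\otimes\RR)$-invariant forms on $\SPD(V)/\RR_{>0}$ are closed and constitute the exterior algebra
\[
\Omega_n=\textstyle\bigwedge(L_1\oplus\dots\oplus L_n).
\]
This is the classical computation of the cohomology of $\mathrm{U}(n)/\mathrm{O}(n)$ and $\mathrm{U}(n)$; see \cite[\S10]{Bor}. Let $\Omega_n^c\subset\Omega_n$ be the ideal generated by $L_n$, and let $\Omega^c=\bigoplus_{n\geq1}\Omega^c_n$. For $K=\QQ$ these are the forms of compact type of \cite{Br23}.

Let $\eta\in\Omega_n$. By \eqref{eq:block}, the forms $\eta(h_s)$ are a tame family. Its restriction to $s_j=0$ is given by the image $\sum\eta'\otimes\eta''$ of $\eta$ under the algebra map $\Omega_n\to\Omega_j\otimes\Omega_{n-j}$ which sends each generator $\omega$ to $\omega\otimes1+1\otimes\omega$. Write $I_n(\eta)\in\EE_n$ for the element attached to this family. Then \eqref{eq:DI} becomes
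\begin{equation}\label{eq:cobar}
DI_n(\eta)=\sum_{0<j<n}\sum(-1)^{|\eta'|}I_j(\eta')\,I_{n-j}(\eta'').
\end{equation}
If $\eta\in\Omega^c_n$, the right side vanishes. We denote the class of $I_n(\eta)$ by $[\eta_c]$; its degree is $|\eta|+1$. We write $[\omega^1_{\sigma,c}]$ for the class of $\omega^1_\sigma\eps_1$, which comes from $L_1$. Let $x$ be the class of $I_1(1)=\eps_1$.

These classes are primitive. In rank one this is automatic. In rank $n\geq2$, consider an orthogonal sum of two non-zero flagged lattices. It remains orthogonal for $h_s$, so every element of $L_n$ vanishes on it, and so does $I_n(\eta)$ for $\eta\in\Omega_n^c$.

\subsection{The algebra generated by the canonical forms}
Let $\KK\subset\EE$ be the subalgebra generated by all $I_n(\eta)$ with $\eta\in\Omega_n$. In a product $I_{n_1}(\eta_1)\cdots I_{n_p}(\eta_p)$, the term with the shortest flag is the form $\pm\eta_1\otimes\dots\otimes\eta_p$ on the graded pieces. So $\KK$ is a free associative algebra. By \eqref{eq:cobar} it is the cobar construction of the coalgebra $\CC\oplus\bigoplus_{n\geq1}\Omega_n$. (Compare the description of Steinberg homology as a bar construction in \cite{Jan}.) Let $\CC\langle\Omega^c\rangle$ denote the tensor algebra on $\Omega^c$, with the degree of each generator raised by one.

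\begin{lem}\label{lem:cobar}
The map $\CC\langle\Omega^c\rangle^{\oplus2}\to H(\KK)$, $(w,w')\mapsto w+w'x$, is bijective.
\end{lem}

\begin{proof}
We have $\Omega_n=\CC\oplus\Omega^c_1\oplus\dots\oplus\Omega^c_n$. Give these summands the levels $0,1,\dots,n$, and extend the level additively to $\KK$. The differential \eqref{eq:cobar} does not lower the level. A term preserves it only if $\eta'$ or $\eta''$ is constant.

The associated graded complex is therefore the cobar construction of a tensor product of two coalgebras. The first is $\CC\oplus\Omega^c$, with $\Omega^c$ primitive. The second is spanned by the constant forms, one in each rank, and is dual to a polynomial ring in one variable. Their cobar constructions have cohomology $\CC\langle\Omega^c\rangle$ and $\CC\oplus\CC x$. By the K\"unneth formula, the lemma holds for the associated graded complex. The elements $w+w'x$ are represented by cocycles of $\KK$ itself, so the spectral sequence of the level filtration degenerates.
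\end{proof}

\section{The Hecke-trivial part}\label{sec:hecke}

The operators $T_\pp$ act on $\EE$: a sublattice $V'\subset V$ carries the same metric and the flag $V'\cap V_j$. They commute with $D$. They fix $\KK$ pointwise, since the forms in $\KK$ depend only on the flagged hermitian space $V\otimes\RR$.

\begin{thm}\label{thm:hecke}
The algebra map $H(\KK)\to H(\EE)=\HH\otimes\CC$ is injective, and its image is the space of Hecke-trivial classes.
\end{thm}

We pass through a complex of slowly growing forms, in the tradition of \cite{Bor,Zuc}.

\subsection{Reduction theory}
Fix $J$. Let $P\subset\GL_n$ be the corresponding parabolic subgroup, with unipotent radical $N$ and Levi subgroup $G=\prod_{i=1}^p\GL_{n_i}$. Let $\Ad$ be the ad\`eles of $K$. Then $Y_J$ is the quotient of
\[
Z=P(K)\backslash P(\Ad)/P(\widehat\OO)
\]
by a compact group, and $Z$ is a finite union of quotients of $P(K\otimes\RR)$ by discrete subgroups. Give $Z$ a left-invariant metric, and write forms in a left-invariant coframe. A \emph{derivative} of a form is the result of applying a left-invariant differential operator, of any order $\geq0$, to one of its coefficients.

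A metrised lattice has Harder--Narasimhan slopes $\mu_1\geq\dots\geq\mu_n$. Define $\varrho\colon Y_J\to[1,\infty)$ to be $1$ plus the largest absolute value of a slope of a graded piece of the flag. Put $Y^1_n=Y_n/\RR_{>0}$, identified with the lattices of degree zero. We use the following standard facts; see \cite{Gra,BS}. The letter $C$ denotes large constants.
\begin{enumerate}[I.]
\item\label{R1} The slopes are Lipschitz functions of the metric. They change by a bounded amount on passing to a sublattice of bounded index. The slopes of $V$ lie between the smallest and largest of the slopes of $V_j$ and $V/V_j$.
\item\label{R2} One has $\mu_j>\mu_{j+1}$ if and only if there is a summand $V_j$ of rank $j$ whose slopes all exceed those of $V/V_j$. It is then unique, and the slopes of $V$ are those of $V_j$ followed by those of $V/V_j$.
\item\label{R3} The set $\{\mu_1-\mu_n\leq b\}\subset Y_n^1$ is compact. The volume of its complement decays exponentially in $b$.
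\item\label{R4} Every point of $Z$ lies within distance $C\varrho$ of a fixed compact set. Hence the injectivity radius is at least $e^{-C\varrho}$, and the orbits of $N$, which are compact and connected, have diameter at most $e^{C\varrho}$.
\end{enumerate}
By convolution, a Lipschitz function can be replaced, up to a bounded error, by a smooth function whose derivatives of positive order are bounded.

A form has \emph{polynomial growth} if each of its derivatives is bounded by a polynomial in $\varrho$. Such forms constitute a subcomplex $\BB(Y_J)\subset A(Y_J)$. By \ref{R1}, these assemble to a Hecke-stable subcomplex $\BB\subset\EE$. It contains $\KK$, whose elements have constant coefficients.

Let $\varphi_\tau$, for $\tau\geq0$, be the rescaling with all $s_j=e^{-\tau}$. On $Z$ it is right translation by a central element of $G$. It preserves the left-invariant vector fields from $G$, and contracts those from $N$ by a factor of at most $e^{-\tau}$.

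\subsection{Polynomial growth suffices}

\begin{lem}\label{lem:growth}
The inclusion $\BB\subset\EE$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
For $b>0$, let $Y_J(b)\subset Y_n$ be the open set where $\mu_j-\mu_{j+1}>b$ for all $j\in J$. By \ref{R2}, it is also the open subset of $Y_J$ where the slopes of each graded piece exceed those of the next by more than $b$. The functions $\varrho$ of $Y_n$ and $Y_J$ agree on it.

The flow $\varphi_\tau$ preserves $Y_J(b)$, and increases the gaps between the slopes of consecutive graded pieces linearly in $\tau$. Let $\tau(y)$ be a smoothing of a large multiple of $\varrho$. Then $y\mapsto\varphi_{u\tau(y)}(y)$, for $0\leq u\leq1$, deforms $Y_J$ into $Y_J(b)$ and preserves $Y_J(b)$. Pull-back along this homotopy preserves polynomial growth, because the flow does not expand. Thus restriction to $Y_J(b)$ is a quasi-isomorphism both for $A$ and for $\BB$. In either case we may replace the complex attached to $Y_J$ by the direct limit $X_J$, as $b\to\infty$, of the complexes attached to the $Y_J(b)$.

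For $j\notin J$, the restriction $X_J\to X_{J\cup j}$ is surjective. To lift a form, multiply it by a cut-off function of a smoothing of $\mu_j-\mu_{j+1}$, supported where this function is large. The cut-off has bounded derivatives. The same argument shows that the restriction is surjective on the common kernel of any set of the other restrictions. By induction on $j$, the total complex of the $X_J$ is quasi-isomorphic to the common kernel of all the maps $X_\emptyset\to X_{\{j\}}$.

By \ref{R3}, this kernel consists of the forms on $Y_n=Y^1_n\times\RR$ supported over a compact subset of $Y_n^1$, with or without polynomial growth along $\RR$. In both cases, contracting $\RR$ shows that it is quasi-isomorphic to the complex of compactly-supported forms on $Y_n^1$.
\end{proof}

\begin{remark}\label{rem:BS}
The proof recovers the isomorphism $H^k(\EE_n)\cong H_c^{k-1}(Y^1_n)\cong H_c^k(Y_n)$, and shows that it is induced by $\alpha\mapsto I(\alpha(h_s))$. The $s_j$ are boundary coordinates on the Borel--Serre compactification of $Y^1_n$. By \eqref{eq:DI}, the same formula is a chain map on all forms which extend to the compactification with zero pull-back to its boundary. Hence $[\eta_c]$ is the relative class $(\eta,0)$ used in \cite{Br23,BPP}.
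\end{remark}

\subsection{Averaging over sublattices}
Choose a non-empty finite set $S$ of primes generating the narrow class group of $K$, and let $T$ be the mean of the $T_\pp$ for $\pp\in S$. Put $\Omega_J=\Omega_{n_1}\otimes\dots\otimes\Omega_{n_p}\subset\BB(Y_J)$.

\begin{lem}\label{lem:invert}
The operator $1-T$ is invertible on the cohomology of $\BB(Y_J)/\Omega_J$.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to the Levi subgroup.} Let $\Pi$ average a form over $N(K)\backslash N(\Ad)$, restrict it to $G$, and pull it back to $P$. This is a chain projector of $\BB(Y_J)$ onto the forms pulled back from $\prod Y_{n_i}$. If $\Pi\beta=0$, then every derivative of $\varphi_\tau^*\beta$ is bounded by an expression
\begin{equation}\label{eq:bound}
C(\varrho+\tau)^C\min\big(1,\,e^{C\varrho-\tau}\big).
\end{equation}
Indeed, a coefficient or a differential operator which involves a direction from $N$ acquires a factor of at most $e^{-\tau}$. Every other derivative has mean zero on the orbits of $N$. It is therefore also bounded by the diameter of the orbit times a derivative along $N$, and \ref{R4} applies.

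The integral of \eqref{eq:bound} over $\tau\geq0$ is bounded by a polynomial in $\varrho$. So the Cartan homotopy of the flow, integrated from $0$ to $\infty$, contracts $\ker\Pi$. Contracting also the factor $\RR^p$ in $\prod Y_{n_i}=\RR^p\times\prod Y^1_{n_i}$, we find that
\[
\BB^1:=\BB\big(Y^1_{n_1}\times\dots\times Y^1_{n_p}\big)\longrightarrow\BB(Y_J)
\]
is a quasi-isomorphism.

A sublattice with quotient $\OO/\pp$ alters exactly one graded piece. Given which piece this is, all its sublattices with quotient $\OO/\pp$ occur equally often. So $T$ preserves $\BB^1$. It acts there as a convex combination, with positive weights, of the operators $T_\pp^{(i)}$ on the factors, for $\pp\in S$ and $1\leq i\leq p$.

Averaging over $\prod\SL_{n_i}(K)\backslash\SL_{n_i}(\Ad)$ splits $\BB^1$ into two $T$-stable subcomplexes, the image $\BB'$ and the kernel $\BB''$.

\emph{Step 2: the complex $\BB'$.} Its coefficients are functions of the $p$ determinants. These lie in the compact Lie group $K^\times\RR_{>0}\backslash\Ad^\times/\widehat\OO^\times$, whose group of components is the narrow class group. The identity component of the centre of $G(K\otimes\RR)$ acts on $\BB'$ through a compact torus, so we may pass to its invariants without changing the cohomology. The invariants decompose according to $p$-tuples $(\chi_i)$ of narrow class characters. The summand with all $\chi_i$ trivial is $\Omega_J$. On any other summand, $T$ is a scalar, namely a convex combination with positive weights of the roots of unity $\chi_i(\pp)$. By the choice of $S$, this scalar is not $1$.

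\emph{Step 3: the complex $\BB''$.} We use property $(\tau)$ for $\SL_m$ over $K$: the trivial representation of $\SL_m(K_\pp)$ is isolated in the automorphic spectrum \cite{Clo}; see also \cite{COU}. It implies that $T_\pp$ has norm less than $1$ on the orthogonal complement of the $\SL_m(\Ad)$-invariant functions in
\[
L^2\big(\GL_m(K)\RR_{>0}\backslash\GL_m(\Ad)/\GL_m(\widehat\OO)\big).
\]
Decompose the $L^2$-space of each factor in this way. On every resulting summand but one, some $T^{(i)}_\pp$ has norm less than $1$, and the others have norm at most $1$. So $T$ has norm at most $e^{-\delta}<1$ on the orthogonal complement of the functions of the determinants.

Let $f$ be a derivative of a form in $\BB''$. By \ref{R3}, $f$ and all its derivatives are square-integrable, and they lie in that complement. Since $T$ commutes with differentiation, Sobolev's inequality and \ref{R4} give $|T^kf|\leq Ce^{C\varrho-\delta k}$. By \ref{R1} we also have $|T^kf|\leq C(\varrho+k)^C$. Use the second bound for $k\leq C\varrho/\delta$ and the first for larger $k$. It follows that $\sum_kT^kf$ converges locally uniformly and is bounded by a polynomial in $\varrho$. Thus $\sum_kT^k$ inverts $1-T$ on $\BB''$.
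\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
Filter by the length of the flag. The graded pieces of $\BB/\KK$ are sums of the complexes $\BB(Y_J)/\Omega_J$, so $1-T$ is invertible on $H(\BB/\KK)$. It is zero on $H(\KK)$. Hence the connecting map $H(\BB/\KK)\to H(\KK)$ vanishes, and $H(\KK)$ is the space of $T$-invariants in $H(\BB)=H(\EE)$. Every Hecke-trivial class is $T$-invariant, and every class from $\KK$ is Hecke-trivial.
\end{proof}

\begin{cor}\label{cor:free}
The primitive Hecke-trivial classes in $\bigoplus_nH_c^{2n}(Y_n;\CC)$ form a Lie algebra $\mathfrak l$, freely generated by $\bigoplus_nL_n$ under $\eta\mapsto[\eta_c]$. In particular $\dim\mathfrak l_n=\dim\gm_n$ for all $n$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:cobar}, the subalgebra $H(\KK)\subset\HH\otimes\CC$ is generated by primitive elements. So it is a Hopf subalgebra, and is the enveloping algebra of its primitives \cite{MM}. These contain the direct sum of $\CC x$ and the free graded Lie algebra on the classes from $\Omega^c$. By Lemma~\ref{lem:cobar} and the Poincar\'e--Birkhoff--Witt theorem, this subspace already accounts for the dimension of $H(\KK)$ in each rank, so there are no other primitives. A class from $\Omega^c_n$ has degree at least $2n$, with equality exactly for $L_n$. This proves the first claim, and the second follows from \eqref{eq:dimL}.
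\end{proof}

\section{A mixed Tate motive from the general linear groups}\label{sec:motive}

\subsection{Background on mixed Tate motives}\label{sec:background}
We recall some facts from \cite{Lev}, \cite{Hub} and \cite[\S\S1--2]{DG}. Motives are cohomological and have rational coefficients.
\begin{enumerate}[I.]
\item The triangulated category of Tate motives over $K$ has a $t$-structure with heart $\MT(K)$. The functors $\gr^W_{2n}$ and the realisation functors are triangulated and $t$-exact.
\item A bounded complex of smooth projective varieties, whose differentials are rational combinations of morphisms, defines a motive. Its complex Betti realisation is computed by the total complex of smooth forms, and the Hodge filtration is induced by the holomorphic degree. The same holds for direct summands cut out by finite groups.
\item An object of $\MT(K)$ lies in $\MT(\OO)$ if and only if, for every $\ell$, its $\ell$-adic realisation is unramified at all finite places not dividing $\ell$.
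\end{enumerate}
Put $\gr_nM=\Hom(\QQ(-n),\gr^W_{2n}M)$. The automorphism group of the fibre functor $\gr=\bigoplus\gr_n$ has a unipotent radical $\mathbf U$, and $\gm$ is the graded Lie algebra of $\mathbf U$. Here $\gm_m$ maps $\gr_nM$ to $\gr_{n-m}M$.

Let $M^\sigma$ be the complex Betti realisation at $\sigma$. The de Rham generator of $\QQ(-n)$ identifies $\gr^W_{2n}M^\sigma$ with $\gr_nM\otimes\CC$. Both $F^n\cap W_{2n}$ and $\overline F{}^n\cap W_{2n}$ map isomorphically onto this space. This gives two isomorphisms of fibre functors $\mathsf f,\bar{\mathsf f}\colon\gr M\otimes\CC\to M^\sigma$, and we define
\[
\psi_\sigma=\mathsf f^{-1}\,\bar{\mathsf f}\in\mathbf U(\CC).
\]
For $K=\QQ$ this is the single-valued element of \cite{Br14}, up to inversion.

We write $\Pexp\int_0^1\Xi(t)\,dt$ for the value at $1$ of the solution of $y'=y\,\Xi$ with $y(0)=1$. By the Magnus expansion, the part of degree $n$ in the logarithm of the right side of \eqref{eq:phi} is $\phi_{n,\sigma}\int_0^1(t^2-t)^{n-1}dt$ plus a Lie polynomial in the $\phi_{m,\sigma}$ with $m<n$. The integral is non-zero, so \eqref{eq:phi} has a unique solution.

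\subsection{The construction}
For a lattice $V$ of rank $n$, let $\hh(V)$ be the two-term complex of smooth projective $\OO$-schemes which computes the cohomology of $\PP(V\oplus\OO)$ relative to the hyperplane $\PP(V)$. It is strictly contravariant for inclusions of direct summands. Its motive is canonically $\QQ(-n)[-2n]$. Let $S_\bullet$ denote smooth singular chains with rational coefficients.

\begin{defn}
Let $\NN$ be the total complex of
\[
\hh(0)\ \oplus\ \bigoplus_{n\geq1}\ \bigoplus_J\ \bigoplus_{V_\bullet}\ \big(S_\bullet(\SPD(V))\otimes\hh(V)\big)_{\Aut(V_\bullet)}\,[\,|J|+1\,],
\]
where $V_\bullet$ runs over the isomorphism classes of lattices of rank $n$ with a flag of type $J$. Besides the differentials of $S_\bullet$ and $\hh$, we take the alternating sum of the maps which delete one non-zero step of the flag. The top step $V$ is included: to delete it, restrict both the metric and $\hh(V)$ to the preceding step.
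\end{defn}

These maps satisfy the simplicial identities. The stabiliser of a simplex in $\SPD(V)$ is finite, so $\NN$ is a direct sum of summands of the $\hh(V)$, indexed by orbits of simplices. It is the filtered union of its subcomplexes involving finitely many orbits. Each of these defines a triangulated Tate motive over $K$. Its cohomology objects lie in $\MT(\OO)$, by smooth and proper base change and fact III of \S\ref{sec:background}. Passing to the limit, we obtain ind-objects
\[
\NN_q=H^{-q}(\NN).
\]

Filter $\NN$ by the rank of $V$. The functor $\gr^W_{2n}$ kills the graded pieces of rank other than $n$. In rank $n$, each $\hh(V)$ has the single cohomology object $\QQ(-n)$, in degree $2n$, and automorphisms of $V$ act trivially on it. What remains is the singular chain complex dual to $\EE_n$. Hence
\begin{equation}\label{eq:gr}
\gr_n\NN_q=H^{\mathrm{BM}}_{2n+q}(Y_n;\QQ).
\end{equation}
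So $\HH$ is the graded dual of $\bigoplus_q\gr\NN_q$. By transposition it is a right $\gm$-module, on which $\gm_m$ raises the rank by $m$ and the degree by $2m$.

\begin{defn}
For $\xi\in\gm$, put $\iota(\xi)=1\cdot\xi$, where $1\in H^0_c(Y_0;\QQ)$ is the unit.
\end{defn}

\section{The single-valued periods are canonical classes}\label{sec:periods}

Fix $\sigma\colon K\to\CC$. The aim of this section is the following result.

\begin{thm}\label{thm:period}
The element $\phi_{n,\sigma}$ acts on $\HH\otimes\CC$ as right multiplication by $[\omega^{2n-1}_{\sigma,c}]$.
\end{thm}

We discard all ranks above an arbitrary fixed bound, so that the filtrations below are finite.

\subsection{The dual of the Hodge realisation}
Let $A_V$ be the complex of smooth forms on $\PP(V^\sigma\oplus\CC)$ whose pull-back to $\PP(V^\sigma)$ vanishes. Replacing $\hh(V)$ by $A_V$ in $\NN$ gives a complex $\NN^\sigma$ which computes the realisations $\NN_q^\sigma$. Their filtrations $F$ and $\overline F$ come from those of $A_V$, and $W_{2n}$ comes from the terms of rank at most $n$.

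Define $\DD$ in the same way as $\EE$, but using forms on $Y_J$ with values in the continuous dual of $A_V$. These are equivariant continuous linear maps $A_V\to A(\SPD(V))$. The differential is $D=d+\sum_{j\geq1}\eps_j$, where $d$ includes the transpose of the differential of $A_V$. If $u$ has rank $m<j$, then $\eps_ju$ is the element of rank $j$ which restricts a form from $V_j$ to $V_m$ and applies $u$.

\begin{lem}\label{lem:dual}
Integration over simplices is a quasi-isomorphism from $\DD$ to the dual of $\NN^\sigma$. It induces quasi-isomorphisms between the annihilators of $F^k$, of $\overline F{}^k$, and of the terms of rank at most $k$. The identification dual to \eqref{eq:gr} is induced by the map
\[
\beta\longmapsto\beta\otimes(2\pi i)^{-n}\int_{V^\sigma}
\]
from $\EE_n$ to the graded piece of $\DD$ of rank $n$.
\end{lem}

\begin{proof}
Filter by the rank, by the length of the flag, and by $F$ or $\overline F$. The Dolbeault cohomology of $A_V$ is $\CC$ in bidegree $(n,n)$, detected by integration, and is zero otherwise. By Hodge theory on the two projective spaces, each Dolbeault complex is continuously homotopy equivalent to its cohomology. The group $\Aut(V_\bullet)$ acts properly on $\SPD(V)$. So the homotopies can be made equivariant, by a partition of unity for forms and by averaging over finite stabilisers for chains. The claims then reduce to de Rham's theorem for $Y_J$. The factor $(2\pi i)^n$ is the integral of the de Rham generator.
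\end{proof}

\subsection{Thom forms}
Pull back the bundle $V^\sigma$ to $Y_J\times(0,1]^J\times[0,1]$, with last coordinate $t$. Give it the metric $h_s$ and the connection
\[
\nabla=\nabla_t-2\log a\,dt,\qquad \nabla_t=d+B_s+t\theta_s .
\]
This is independent of the frame, and compatible with setting $s_j=1$. The last term removes a logarithmic pole which would otherwise appear for quotients of rank one. Since $\nabla_0$ is flat and $\nabla_0\theta_s=-\theta_s^2$, the curvature is
\begin{equation}\label{eq:curv}
R=(t^2-t)\,\theta_s^2+dt\wedge(\theta_s+2\nabla_t\log a).
\end{equation}

Let $z_1,\dots,z_n$ be the coordinates of $v\in V^\sigma$ in the unitary frame. Regard the frame $e_i$ and its dual frame $e^i$ as odd variables, and put
\[
\mathsf a=-|z|^2+\nabla\sum_i(z_ie_i+\bar z_ie^i)-\sum_{i,k}R_{ik}\,e_ie^k .
\]
Following \cite{MQ}, let $U_J$ be the coefficient of $e_1e^1\cdots e_ne^n$ in $\exp\mathsf a$. It is a form of degree $2n$ on the total space. Because of its Gaussian decay, we may view it as a form with values in $A_V$. Let $E_J=\det(-R)$ be its restriction to the zero section.

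\begin{lem}\label{lem:thom}
\begin{enumerate}[(i)]
\item The form $U_J$ is closed, and its integral over $V^\sigma$ is $(2\pi i)^n$.
\item At $t=0$ it takes values in $F^nA_V$, and at $t=1$ in $\overline F{}^nA_V$. At both ends its restriction to any proper summand vanishes.
\item Let $V_m$ be a summand contained in $V_j$ for all $j\in J$. Then $U_J|_{V_m}$ is tame. Its restriction to $s_j=0$ is $U'|_{V_m}\wedge E''$, where $U'$ is attached to $V_j$ and $E''$ to $V/V_j$.
\item The forms $E_J$ are a tame family $E^{(n)}$, and
\[
I(E^{(n)})=-(t^2-t)^{n-1}\,dt\wedge w_n
\]
for a cocycle $w_n\in\EE_n$ which represents $[\omega^{2n-1}_{\sigma,c}]$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\kappa$ be the odd derivation which kills forms and satisfies $\kappa e_i=\bar z_i$, $\kappa e^i=z_i$. By the Bianchi identity, both $\nabla\mathsf a$ and $\kappa\mathsf a$ equal $-d|z|^2+\nabla^2\sum(z_ie_i+\bar z_ie^i)$. Thus $\nabla\exp\mathsf a=\kappa\exp\mathsf a$. The right side has no term of top degree in the $e_i$ and $e^i$, and $e_1e^1\cdots e_ne^n$ is parallel. Hence $dU_J=0$. On a fibre, $U_J$ is the product of the forms $-e^{-|z_i|^2}dz_i\wedge d\bar z_i$, each of integral $2\pi i$.

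(ii) At both ends $R=0$, so $U_J$ is divisible by the product of the components of $\nabla\sum z_ie_i$, and by that of the components of $\nabla\sum\bar z_ie^i$. At $t=0$ the former are the components of $dz+B_sz$, which are linear combinations of the differentials $dv_k$ of flat coordinates. At $t=1$ the connection matrix is $-B_s^*$, and the latter are the complex conjugates of the components of $dz+B_sz$. So $U_J$ is divisible by $dv_1\wedge\dots\wedge dv_n$ at $t=0$, and by its conjugate at $t=1$.

(iii) By \eqref{eq:block}, modulo $s_j$ we have
\[
\nabla\equiv\nabla'\oplus\big(\nabla''+d((1-2t)\log\lambda)\big).
\]
The extra term is a closed scalar form, so $R\equiv R'\oplus R''$. For $v\in V_m^\sigma$, the coordinates $z_i$ are independent of $s$ and vanish for $i>j$. Hence $\mathsf a\equiv\mathsf a'-\sum R''_{ik}e_ie^k$ on $V_m^\sigma$. This expression does not involve $s_j$, and its exponential gives the stated product.

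(iv) Tameness is the case $V_m=0$ of (iii). By \eqref{eq:curv}, every $\tr R^k$ is a multiple of $dt$. All products therefore vanish in Newton's identities, and $\det(-R)=-\frac1n\tr R^n$. As $\nabla_t(\theta_s^2)=0$, this gives
\[
E_J=-(t^2-t)^{n-1}\,dt\wedge\big(\omega_\sigma^{2n-1}(h_s)+d\gamma_J\big),\qquad \gamma_J=2\tr\big(\log a\cdot\theta_s^{2n-2}\big).
\]
Modulo $s_j$, the matrix $\theta_s$ has two blocks of size at most $n-1$. By \eqref{eq:CH}, $\gamma_J$ is divisible by every $s_j$. So $\gamma$ is a tame family which vanishes on the faces $s_j=0$, and $I(d\gamma)=DI(\gamma)$ by \eqref{eq:DI}.
\end{proof}

\subsection{Comparison of the two splittings}
In rank $n$ put $\Theta_{n,n}=U_\emptyset$. For $1\leq m<n$ put
\[
\Theta_{m,n}=\sum_{\min J=m}\big\langle U_J|_{V_m}\big\rangle .
\]
These are even elements with values in $A_{V_m}$, polynomial in $t$ and $dt$. Apply \eqref{eq:stokes} and Lemma~\ref{lem:thom}(i),(iii). With $d$ acting on all variables, including $v$ and $t$, we obtain
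\begin{equation}\label{eq:Theta}
\Big(d+\sum_{m<j<n}\eps_j\Big)\Theta_{m,n}\,\eps_n
=-\eps_m\sum_{m<k\leq n}\Theta_{k,n}|_{V_m}\,\eps_n+\sum_{m\leq k<n}\Theta_{m,k}\,\eps_k\cdot I(E^{(n-k)}).
\end{equation}
The faces $s_j=1$ with $j>m$ give the sum on the left. The face $s_m=1$ gives the first sum on the right, and the faces $s_k=0$ give the second.

Define a map $\Phi\colon\DD\to\EE[t,dt]$ by $\Phi(1)=1$ in rank zero, and by
\[
\Phi(u)=\sum_{n\geq m}\bar u(\Theta_{m,n})\,\eps_n\qquad\text{for } u=\bar u\,\eps_m\text{ of rank }m\geq1 .
\]
Here $\bar u$ is evaluated on the flagged lattice $V_m$ and paired with $A_{V_m}$. Put $\Xi(t)=\sum_n(t^2-t)^{n-1}w_n$, so that $\sum_nI(E^{(n)})=-dt\,\Xi(t)$.

\begin{lem}\label{lem:Phi}
We have $(D+dt\,\partial_t)\Phi(u)=\Phi(Du)+dt\,\Phi(u)\,\Xi(t)$.
\end{lem}

\begin{proof}
For $m\geq1$, write $D'=d+\sum_{j<m}\eps_j$. Then
\[
Du=(D'\bar u)\eps_m-\sum_{k>m}(\eps_m\bar u)\,\eps_k .
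\]
By the Leibniz rule, the part of rank $n$ in $(D+dt\,\partial_t)\Phi(u)$ is $(D'\bar u)(\Theta_{m,n})\eps_n$ plus $(-1)^{|\bar u|}\bar u$ applied to \eqref{eq:Theta}. The term with $D'\bar u$ and the first sum on the right of \eqref{eq:Theta} together give $\Phi(Du)$. The second sum gives $-(-1)^{|\bar u|}\Phi(u)\,dt\,\Xi(t)$. This equals $dt\,\Phi(u)\,\Xi(t)$, because $\Phi(u)$ and $\bar u$ have opposite parity.

For $u=1$, the element $Du=\sum_k\eps_k$ restricts forms to the origin. Hence $\Phi(Du)=\sum_nI(E^{(n)})=-dt\,\Xi(t)$, and both sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:period}]
Let $\Phi_t$ be the restriction of $\Phi$ to a value of $t$. By Lemma~\ref{lem:Phi} it is a chain map, and on cohomology $\partial_t\Phi_t(u)=\Phi_t(u)\,[\Xi(t)]$. Therefore
\begin{equation}\label{eq:holonomy}
\Phi_1(u)=\Phi_0(u)\cdot\Pexp\int_0^1\sum_n(t^2-t)^{n-1}[\omega^{2n-1}_{\sigma,c}]\,dt\qquad\text{for }u\in H(\DD).
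\end{equation}

By Lemma~\ref{lem:dual}, we may view $u$ as a linear form on $\NN_q^\sigma$. We claim that $\Phi_0(u)=u\circ\mathsf f$. The dual of $\NN^\sigma_q$ is the direct sum of the annihilators of the subspaces $W_{2n-2}+F^{n+1}$, so suppose that $u$ lies in one of them. Then $u\circ\mathsf f$ is concentrated in rank $n$.

First represent $u$ by a cocycle supported in ranks $\geq n$. This shows that $\Phi_0(u)$ vanishes in ranks below $n$. It also shows that $\Phi_0(u)$ agrees with $u\circ\mathsf f$ in rank $n$, because pairing with $U_\emptyset$ is left inverse to the map in Lemma~\ref{lem:dual}.

Next represent $u$ by a cocycle which annihilates $F^{n+1}$. By Lemma~\ref{lem:thom}(ii), at $t=0$ we have $\Theta_{m,k}=0$ for $m<k$, and $\Theta_{k,k}$ takes values in $F^k$. So $\Phi_0(u)$ vanishes in ranks above $n$. This proves the claim.

The same argument gives $\Phi_1(u)=u\circ\bar{\mathsf f}=\Phi_0(u)\cdot\psi_\sigma$. Thus $\psi_\sigma$ acts on $\HH\otimes\CC$ as right multiplication by the path-ordered exponential in \eqref{eq:holonomy}. Compare this with \eqref{eq:phi}. In each of the two exponentials, the part of degree $n$ is the same non-zero multiple of the $n$th coefficient plus the same non-commutative polynomial in the earlier ones. The theorem follows by induction on $n$.
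\end{proof}

\begin{ex}
In rank one, a unit $\varepsilon$ defines a loop in $Y^1_1$, over which $\omega^1_\sigma$ has integral $\pm\log|\sigma\varepsilon|^2$. This is the single-valued period of the Kummer motive of $\varepsilon$. For $K=\QQ$, the integral of $\omega^5$ over the cycle given by the wheel with three spokes is $60\,\zeta(3)$ \cite[Appendix~A]{BPP}. Multiplying by $\int_0^1(t^2-t)^2dt=\frac1{30}$ gives $2\zeta(3)$, the single-valued zeta value.
\end{ex}

\section{The motivic Lie algebra in the cohomology of the general linear group}\label{sec:proofs}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:3}]
Let $\mathfrak g'\subset\gm\otimes\CC$ be the Lie subalgebra generated by all the $\phi_{n,\sigma}$. By Theorem~\ref{thm:period}, a Lie polynomial in the $\phi_{n,\sigma}$ acts on $\HH\otimes\CC$ as right multiplication by the same polynomial in the $[\omega^{2n-1}_{\sigma,c}]$. Hence every $\xi\in\mathfrak g'$ acts as right multiplication by $\iota(\xi)=1\cdot\xi$, and $\iota$ maps $\mathfrak g'$ homomorphically onto the Lie algebra $\mathfrak l$ of Corollary~\ref{cor:free}. By that corollary,
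\[
\dim\gm_n\geq\dim\mathfrak g'_n\geq\dim\mathfrak l_n=\dim\gm_n .
\]
So $\mathfrak g'=\gm\otimes\CC$, and $\iota\otimes\CC$ is an isomorphism onto $\mathfrak l$. This proves Theorem~\ref{thm:3}.

The map $\iota$, the coproduct and the Hecke operators are all defined over $\QQ$, which gives the first statement of Theorem~\ref{thm:1}. Finally, the equation $u=T_\pp u$ expresses the component of $u$ with ideal class $[\pp]^{-1}$ as a linear function of the component of $\OO^n$. Every ideal class contains a prime. Hence a Hecke-trivial class is determined by its restriction to $\SPD(\OO^n)/\GL_n(\OO)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
The first two statements are \eqref{eq:gr} and the preceding proof. By Lemma~\ref{lem:cobar} and Theorem~\ref{thm:hecke}, $\iota$ identifies the enveloping algebra of $\gm$ with a Hopf subalgebra of $\HH$. A connected Hopf algebra is free as a module over any Hopf subalgebra \cite[Theorem~4.4]{MM}. So each direct summand $\bigoplus_nH_c^{2n+q}(Y_n;\QQ)$ is a free graded module. Dually, $\NN_q$ is a direct sum of Tate twists of the regular representation of $\mathbf U$, and is therefore injective. This sum is non-empty for $q=0$, since $\gr_0\NN_0=\QQ$. Every finite-dimensional graded representation of $\mathbf U$ embeds into a finite sum of twists of the regular one.
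\end{proof}

The whole enveloping algebra of $\gm$ consists of Hecke-trivial classes, so it also restricts injectively to the components of the free modules.

\begin{cor}
The dimension of $H_c^{2n}(\SPD(\OO^n)/\GL_n(\OO);\QQ)$ is at least the coefficient of $X^n$ in $\big(1-\sum_{k\geq1}d_kX^k\big)^{-1}$.
\end{cor}

\subsection{Applications to \texorpdfstring{$\GL_n(\ZZ)$ and $\mathcal A_n$}{GLn(Z) and An}}

\begin{cor}\label{cor:Z}
Let $K=\QQ$. The embedding of $\gm\otimes\RR$ into $\HH\otimes\RR$ constructed in \cite{BPP} agrees with $\iota\otimes\RR$, up to the automorphism of $\gm$ which is $(-1)^n$ in degree $n$. In particular it is defined over $\QQ$. It factors through an embedding
\[
\gm\lhook\joinrel\longrightarrow\bigoplus_{n>0}W_0H_c^{2n}(\mathcal A_n;\QQ).
\]
\end{cor}

\begin{proof}
The embedding of \cite{BPP} sends certain generators of $\gm\otimes\RR$ to the relative classes of the forms $\omega^{4k+1}$. These are our classes, by Remark~\ref{rem:BS}. By \cite[\S4]{BPP}, those generators satisfy \eqref{eq:phi} with $\psi_\sigma$ or $\psi_\sigma^{-1}$ on the left. The integrand in \eqref{eq:phi} is symmetric under $t\mapsto1-t$. So the ordering convention is immaterial, and inverting $\psi_\sigma$ changes the sign of every generator. The generators of \cite{BPP} are therefore the $\phi_{2k+1,\sigma}$ up to a common sign, and the first claim follows from Theorem~\ref{thm:3}.

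By \cite[Theorems~1.1 and~1.2, and \S1.3]{BCGP}, $\bigoplus_nW_0H_c^\bullet(\mathcal A_n;\QQ)$ is a Hopf subalgebra of $\HH$ whose real span contains the classes $[\omega_c^{4k+1}]$. It therefore contains $\iota(\gm)$.
\end{proof}

\end{document}
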